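\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}^{1}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\BY}{\mathbb{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}

\title{\bf Logarithmic full field algebras and full conformal field theories in all genera}
\author{Claude}
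\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple $\N$-graded self-contragredient $C_{2}$-cofinite vertex operator algebra, not necessarily rational or unitary. We show that the diagonal $V\otimes V$-module is a logarithmic full field algebra with a nondegenerate invariant bilinear form. On every compact Riemann surface it has, up to a scalar, exactly one system of single-valued correlation functions. These systems are compatible with sewing, with an anomaly depending only on the central charge. We also prove a norm estimate for conformal blocks of $C_{2}$-cofinite vertex operator algebras. It yields a Hilbert space on which Riemann surfaces with analytically parametrized boundary act by trace class operators.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper constructs a full conformal field theory, on Riemann surfaces of every genus, from a simple vertex operator algebra $V$ subject to three conditions: (i) $V$ has no elements of negative weight. (ii) $V$ is isomorphic to its contragredient module. (iii) $V$ is $C_{2}$-cofinite. Neither complete reducibility nor unitarity is assumed, so the correlation functions may contain logarithms. The result is Theorem \ref{main}. If (i) and (iii) hold and $V_{(0)}=\C\one$, then simplicity and (ii) are necessary already in genus zero (Proposition \ref{converse}).

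Segal's definition \cite{S} asks for a space of states on which surfaces with parametrized boundary act projectively by trace class operators, with gluing represented by composition and trace. Huang and Kong \cite{HK1} introduced full field algebras as an algebraic form of its genus-zero part. They constructed the diagonal full field algebra $\bigoplus_{a}W^{a}\otimes (W^{a})'$ and its invariant form when $V$ is simple, rational and $C_{2}$-cofinite, satisfies (i) and $V_{(0)}=\C\one$, and has no other irreducible module with a nonzero element of weight zero. They proved modular invariance in genus one in \cite{HK2}. Kong \cite{K} identified full field algebras, in the rational case, with commutative algebras in a braided category. Moriwaki \cite{Mo} proved convergence of all iterated operator product expansions for non-logarithmic full vertex operator algebras under a $C_{1}$-cofiniteness condition.

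Higher genus has mostly been studied topologically. Consistent correlators were constructed from modular fusion categories by Fjelstad, Fuchs, Runkel and Schweigert \cite{FFRS}. For strongly rational $V$, Damiolini and Woike \cite{DW} showed that the conformal blocks of $V$ form a modular functor, which connects the topological and geometric settings. In the logarithmic case the diagonal space of states goes back to work of Gaberdiel, Kausch and Runkel \cite{GK,GR}, and was described as a coend by Fuchs, Schweigert and Stigner \cite{FSS}. Fuchs and Schweigert \cite{FS} classified, and Woike \cite{W} constructed, consistent correlators in the modular functor of a non-semisimple modular category. McRae \cite{Mc3} has recently proved that the modules for every $V$ as above form such a category.

These topological correlators are morphisms in a category. To read them as functions on Riemann surfaces one needs a comparison with the conformal blocks of $V$, and M\"uller and Woike \cite{MW} point out that none is available beyond the rational case. We work directly with functions and need no comparison. For operators on Hilbert spaces, the closest general result known to us is the genus-zero theory that Henriques and Tener \cite{HT} attach to a conformal net, which is a unitary object. To our knowledge, our results in positive genus are new for general non-rational $V$, and the trace class statement is new even for general rational $V$.

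The construction has two main steps. The first concerns systems of correlation functions on a fixed surface. The diagonal algebra has no local modules other than sums of copies of itself. We combine this with the sewing and factorization theorems of Gui and Zhang \cite{GZ2,GZ3} to show that sewing is bijective on such systems. Hence they form a line on each surface, just as the conformal blocks of a holomorphic vertex operator algebra do, and modular invariance follows.

The second step replaces unitarity. We show that every module has a norm satisfying energy bounds like those of the unitary theory \cite{CKLW}, and that conformal blocks decay exponentially in every such norm. If decay failed, a high-energy limit would produce a nonzero classical stress tensor, and $C_{2}$-cofiniteness would force this holomorphic function to be nilpotent. The resulting inner product is auxiliary, and we make no claim of reflection positivity.

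Section 1 contains definitions and the results on conformal blocks that we quote. Section 2 treats genus zero, Section 3 invariant forms and sewing, and Section 4 the anomaly. The norm estimates are in Section 5. Section 6 applies all this to the diagonal module; it is the only place where \cite{Mc3} is used.

\section{Definitions and basic properties}

Throughout, $V=\coprod_{n\in\N}V_{(n)}$ is a $C_{2}$-cofinite vertex operator algebra with conformal element $\omega$ and central charge $c$. Modules are grading-restricted generalized modules, and intertwining operators may be logarithmic. We write $W'$ for the contragredient and $\overline{W}$ for the algebraic completion of $W$. A functional is applied to an element of $\overline{W}$ by summing over homogeneous components.

The $V$-modules form a finite abelian braided monoidal category $(\mathcal{C},\boxtimes)$ \cite{H3,HLZ,Mc1}. All weights and $c$ are rational \cite{Mi}. The $V^{\otimes N}$-modules form the $N$-th Deligne power of $\mathcal{C}$ \cite{Mc2}. In particular, each is a quotient of a finite sum of {\it product modules} $W_{1}\otimes\cdots\otimes W_{N}$.

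Let $\mathcal{D}$ be the category of $V\otimes V$-modules, with the braiding reversed in the second factor and with twist $\theta=e^{2\pi i(L^{L}(0)-L^{R}(0))}$. For $h\in\R^{2}$, let $P_{h}$ be the projection to the joint generalized eigenspace of $L^{L}(0)$ and $L^{R}(0)$. Given $\log z$, put $\log\bar z=\overline{\log z}$ and
\[
z^{\LL}=z^{L^{L}(0)}\bar z^{L^{R}(0)},\qquad D_{z}=zL^{L}(-1)+\bar zL^{R}(-1).
\]
As in \cite{HK1}, an intertwining operator $\Y$ among objects of $\mathcal{D}$ has a {\it splitting} $\Y(u;z)=z^{\LL}\Y(z^{-\LL}u,1)z^{-\LL}$. Let $\Y_{X,Y}$ be the canonical intertwining operator of type $\binom{X\boxtimes Y}{X\;Y}$. For product modules its splitting is a tensor product of two chiral intertwining operators, evaluated at $z$ and $\bar z$. The description of associativity and braiding in \cite{HLZ} therefore applies to splittings, first for product modules and then in general by naturality. This gives the following dictionary.

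By an {\it algebra} we mean a nonzero commutative associative unital algebra $F$ in $\mathcal{D}$ with $\theta_{F}=1$. Let $\iota:V\otimes V\to F$ be its unit and put $\one=\iota(\one\otimes\one)$. Its multiplication gives a single-valued splitting $\BY$ satisfying
\begin{align}
\BY(\iota(a\otimes b);z)&=Y^{L}(a,z)Y^{R}(b,\bar z),\label{unit}\\
\BY(u;z)v&=e^{D_{z}}\BY(v;-z)u,\label{skew}\\
\BY(u;z_{1})\BY(v;z_{2})&=\BY(\BY(u;z_{1}-z_{2})v;z_{2}),\label{assoc}
\end{align}
the last for $|z_{1}|>|z_{2}|>|z_{1}-z_{2}|>0$. An $F$-module in $\mathcal{D}$ is an object $M$ with a splitting $\Y_{M}$ of type $\binom{M}{F\;M}$ satisfying the analogues of (\ref{unit}) and, for positive $z_{1},z_{2}$, of (\ref{assoc}). It is {\it local} if $\Y_{M}(u;z)$ is single-valued, that is, if the action is unchanged by the double braiding.

Let $\mathbb{F}_{n}(\C)$ be the space of $n$-tuples of distinct complex numbers.

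\begin{defn}\label{ffa}
A {\it logarithmic conformal full field algebra over $V\otimes V$} consists of $F\in\mathcal{D}$ with $\theta_{F}=1$, an injective module map $\iota:V\otimes V\to F$, and maps $m_{n}:F^{\otimes n}\times\mathbb{F}_{n}(\C)\to\overline{F}$, linear in the first argument and smooth in the second, with the following properties.
\begin{enumerate}
\item $m_{1}(u;0)=u$, and an additional argument $\one$ does not change $m_{n}$.
\item $m_{n}$ is invariant under permutations of the pairs $(u_{j},z_{j})$.
\item For $\alpha\in\C^{\times}$, $\alpha^{\LL}m_{n}(\mathbf{u};\mathbf{z})=m_{n}(\alpha^{\LL}u_{1},\dots,\alpha^{\LL}u_{n};\alpha\mathbf{z})$.
\item $\BY(u;z)v=m_{2}(u,v;z,0)$ is the splitting of an intertwining operator and satisfies (\ref{unit}).
\item If $|z^{(i)}_{p}|+|z^{(j)}_{q}|<|z_{i}-z_{j}|$ for all $i\ne j$ and all $p,q$, then
\[
\sum_{h_{1},\dots,h_{k}}m_{k}\big(P_{h_{1}}m_{l_{1}}(\mathbf{u}^{(1)};\mathbf{z}^{(1)}),\dots,P_{h_{k}}m_{l_{k}}(\mathbf{u}^{(k)};\mathbf{z}^{(k)});z_{1},\dots,z_{k}\big)
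\]
converges absolutely to the value of $m_{l_{1}+\cdots+l_{k}}$ on the vectors $u^{(i)}_{p}$ at the points $z_{i}+z^{(i)}_{p}$.
\end{enumerate}
\end{defn}

When $L^{L}(0)$ and $L^{R}(0)$ are diagonalizable, this is a conformal full field algebra over $V\otimes V$ in the sense of \cite{HK1}.

We next recall conformal blocks \cite{FB,GZ1}. A {\it chart} at a point is a holomorphic coordinate vanishing there, and $\zeta$ is the standard coordinate on $\PP$. A {\it pointed surface} is a compact Riemann surface $\Sigma$, possibly disconnected, with charts $\eta_{1},\dots,\eta_{N}$ at distinct points, at least one on each component. Let $\mathcal{V}$ be its vertex algebra bundle and $K_{\Sigma}$ its canonical bundle. A meromorphic section $\sigma$ of $\mathcal{V}\otimes K_{\Sigma}$ with poles only at the marked points acts on a $V^{\otimes N}$-module $W$ by $\sum_{i}\Res_{\eta_{i}=0}Y_{i}(\sigma,\eta_{i})$. A {\it block} is a linear functional on $W$ vanishing on the images of all these operators. We use four known results.

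\begin{description}
\item[(B1)] {\it Charts and positions} \cite{H1,FB,GZ2}. A biholomorphic germ $g$ fixing $0$, with a choice of $\log g'(0)$, acts on modules by an operator $\U(g)$. This action integrates $z^{n+1}\partial_{z}\mapsto L(n)$, $n\ge0$. Composition with $\U(g)^{-1}$ identifies blocks for a chart $\eta$ with blocks for $g\circ\eta$. With $g_{z}(t)=g(z+t)-g(z)$, intertwining operators satisfy
\begin{equation}\label{coord}
\U(g)\Y(w,z)=\Y(\U(g_{z})w,g(z))\U(g).
\end{equation}
On a fixed surface, the blocks for the charts $\eta_{i}-z_{i}$ form a holomorphic vector bundle with a flat connection, compatible with changes of charts. Its horizontal sections satisfy $\partial_{z_{i}}\psi=\psi\circ L_{i}(-1)$.

\item[(B2)] {\it Vacua} \cite{GZ1}. If a marked point carrying $V$ is added, evaluation at $\one$ is a bijection from the new blocks to the old ones.

\item[(B3)] {\it Sewing} \cite{GZ2}. Suppose that charts $\xi_{j},\varpi_{j}$ $(1\le j\le k)$ map disjoint neighborhoods, containing no other marked points, onto discs of radii $r_{j},r'_{j}$ with $r_{j}r'_{j}>1$. Sew by $\xi_{j}\varpi_{j}=1$, and assume that the result is a pointed surface. Let $\psi$ be a block on $W\otimes M\otimes M'$, with the $V^{\otimes k}$-module $M$ placed at the $\xi_{j}$ and $M'$ at the $\varpi_{j}$. Regard the projections $P_{h}$, $h\in\R^{k}$, as elements of $M\otimes M'$. Then $\sum_{h}\psi(w\otimes P_{h})$ converges absolutely to a block on the sewn surface. The convergence is locally uniform in holomorphic families.

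\item[(B4)] {\it Factorization} \cite{GZ3}, \cite[Section 0.2]{GZ4}. Let $\Sigma_{2}$ be a pointed surface with $k$ outgoing points, and with a module $X$ at its remaining marked points, if any. There are a $V^{\otimes k}$-module $E$ and a block $\varepsilon$ on $X\otimes E'$ such that every block on $X\otimes M'$ comes from $\varepsilon$ through a unique module map $E\to M$. Sew the outgoing points to $k$ points of another pointed surface $\Sigma_{1}$, and assume that the result $\Sigma$ is pointed. Then sewing with $\varepsilon$ is a bijection from blocks on $W\otimes E$ over $\Sigma_{1}$ to blocks on $W\otimes X$ over $\Sigma$.
\end{description}

A {\it full block} over $\Sigma$, on a $(V\otimes V)^{\otimes N}$-module, is a block over $\Sigma\sqcup\overline{\Sigma}$ with charts $\eta_{i}$ and $\bar\eta_{i}$. A family of full blocks is {\it horizontal} if it is locally the restriction of a horizontal section in which the points of $\Sigma$ and $\overline{\Sigma}$ move independently. Such families are real analytic and continue uniquely along paths. We always apply (B3) with the parameters of $\Sigma$ and $\overline{\Sigma}$ independent. In particular, sewing preserves horizontality in the remaining points.

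The full blocks on $X\otimes Y\otimes M'$ over $(\PP;\zeta-z,\zeta,1/\zeta)$ are the maps $f\circ\Y_{X,Y}(\cdot\,;z)$ with $f\in\Hom(X\boxtimes Y,M)$. For product modules this is the usual description of three-point blocks, and the general case follows by left exactness. Likewise, full blocks on $Y\otimes M'$ over $(\PP;\zeta,1/\zeta)$ are module maps $Y\to M$. So (B4) has the following two special cases.

\begin{description}
\item[(F1)] Let $\phi$ be a full block with $X,Y\in\mathcal{D}$ at the charts $\xi-z$ and $\xi$. Suppose that the disc $|\xi|\le|z|$ lies in the domain of $\xi$ and contains no other marked points. Then $\phi(\cdot,x,y)=\psi(\cdot,\Y_{X,Y}(x;z)y)$ for a unique full block $\psi$ with $X\boxtimes Y$ at $\xi$.

\item[(F2)] There are a $(V\otimes V)^{\otimes2}$-module $E$ and elements $\varepsilon_{h}\in E$, $h\in\R^{2}$, with two properties. First, for $X\in\mathcal{D}$ there is a bijection $f\mapsto\hat f$ from $\End_{\mathcal{D}}X$ to $\Hom(E,X\otimes X')$ with $\hat f(\varepsilon_{h})=fP_{h}$. Second, if a pointed surface $\Sigma$ is obtained from $\tilde\Sigma$ by sewing one pair of charts, then every full block over $\Sigma$ is $\sum_{h}\psi(\cdot,\varepsilon_{h})$ for a unique full block $\psi$ over $\tilde\Sigma$ with $E$ at that pair.
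\end{description}

\section{Commutative algebras and full field algebras}

Fix an algebra $F$. For $u\in F$ and a chart $\eta$, let $u_{\eta}$ denote $u$ placed at $\eta$, with the identification
\[
u_{\eta}=\big(\U^{L}(g)\,\U^{R}(\bar g)u\big)_{g\circ\eta},\qquad \bar g(z)=\overline{g(\bar z)}.
\]
The choice of $\log g'(0)$ is irrelevant because $\theta_{F}=1$. An {\it insertion} is an unordered finite collection of such vectors at distinct points. These points form its {\it support}.

\begin{defn}
Let $\Sigma$ be a compact Riemann surface, $Q$ a set of $k$ points with fixed charts, $X$ a $(V\otimes V)^{\otimes k}$-module, and $\Omega\subset\Sigma\setminus Q$ an open set meeting every component. A {\it system of correlation functions} on $\Omega$, or simply a {\it system}, assigns numbers $\phi(a,x)$, multilinearly, to insertions $a$ supported in $\Omega$ and vectors $x\in X$, subject to three conditions.
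\begin{description}
\item[(S1)] On supports meeting every component of $\Sigma$, $\phi$ is a horizontal family of full blocks.
\item[(S2)] $\phi(a,\one_{\eta},x)=\phi(a,x)$.
\item[(S3)] $\phi(a,u_{\eta-z},v_{\eta},x)=\phi(a,(\BY(u;z)v)_{\eta},x)$ for small $z\ne0$.
\end{description}
The space of systems on $\Sigma\setminus Q$ is denoted by $\Cor(\Sigma,Q;X)$, and by $\Cor(\Sigma)$ if $Q$ is empty and $X=\C$.
\end{defn}

Systems are single-valued by definition. By (S2), it suffices to define them on supports meeting every component. By (\ref{coord}), (S3) holds for all charts at a point if it holds for one. By (B3) and analyticity, it then holds on any coordinate disc in $\Omega$ that avoids the support of $a$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item For a family satisfying {\rm (S1)}, each of {\rm (S2)} and {\rm (S3)} holds on a connected component of the space of ordered configurations in $\Omega$ as soon as it holds at one point of it.
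\item If $\Omega$ is the complement of disjoint closed coordinate discs centered at the points of $Q$, every system on $\Omega$ extends uniquely to $\Sigma\setminus Q$.
\item If {\rm (F1)} or {\rm (F2)} is applied to the blocks of a system on $\Omega$, at a closed disc or a circle disjoint from $\Omega$, the resulting blocks form a system on $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both sides of (S2) and of (S3) are horizontal families of full blocks, by (B2), (B3) and the $L(-1)$-derivative and commutator formulas for $\BY$. So the set where they agree is open and closed. This proves 1. In 2, the inclusions of configuration spaces are homotopy equivalences. Hence horizontal families extend uniquely, and 1 applies.

For 3, extend one of the resulting blocks horizontally to nearby configurations. Its sewing is horizontal and so agrees with the given system. The uniqueness in (F1) or (F2) now gives (S1). The two sides of (S2), or of (S3), are blocks with the same sewing; for (S3) this uses the absolute convergence of the double series in (B3). They are therefore equal.
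\end{proof}

\begin{prop}\label{sphere}
The products $\BY(u_{1};z_{1})\cdots\BY(u_{n};z_{n})\one$, defined for $|z_{1}|>\cdots>|z_{n}|>0$, extend to permutation invariant real analytic maps $m_{n}$ on $\mathbb{F}_{n}(\C)$. With $u_{j}$ placed at $\zeta-z_{j}$ and $w'$ at $1/\zeta$, the functions $\langle w',m_{n}(\mathbf{u};\mathbf{z})\rangle$ form a nonzero element of $\Cor(\PP,\infty;F')$.
\end{prop}
\begin{proof}
On each chamber where the $|z_{j}|$ are nonzero and distinct, define $m_{n}$ as the product in order of decreasing modulus. By (B2) and (B3), this is a single-valued horizontal family on the chamber.

Two adjacent chambers are separated by a wall, on which exactly two moduli agree, say those of the positions $z,z'$ of $u,v$. The wall is connected. Near a point of it where $|z-z'|$ is very small, (\ref{assoc}) and (\ref{skew}) give, on the two sides respectively,
\begin{align*}
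\BY(u;z)\BY(v;z')&=\BY(\BY(u;z-z')v;z'),\\
\BY(v;z')\BY(u;z)&=\BY(e^{D_{z'-z}}\BY(u;z-z')v;z)=\BY(\BY(u;z-z')v;z').
\end{align*}
These identities can be substituted in the longer product, since all the multiple series converge absolutely by (B3). The common expression is horizontal across the wall. So the two families continue each other at this point, and hence along the whole wall.

The complement of the chambers and walls is a closed finite union of submanifolds of codimension at least two. Every loop in $\mathbb{F}_{n}(\C)$ can be moved off it. Thus the family has trivial monodromy and extends to $\mathbb{F}_{n}(\C)$. It is permutation invariant by construction. Condition (S2) holds in the chambers, and we have just verified (S3) at some configurations. Now apply Lemma \ref{basic}. Finally, $m_{1}(u;z)=e^{D_{z}}u$, so the system is nonzero.
\end{proof}

\begin{lemma}\label{ope}
Let $\phi$ be a system on $\Omega$. Let $\eta$ map a subset of $\Omega$ avoiding the support of $a$ onto a disc centered at $0$. For distinct $z_{1},\dots,z_{l}$ in this disc,
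\[
\phi(a,(u_{1})_{\eta-z_{1}},\dots,(u_{l})_{\eta-z_{l}},x)=\phi(a,m_{l}(\mathbf{u};\mathbf{z})_{\eta},x).
\]
In particular, if $\Sigma$ is connected, an element of $\Cor(\Sigma)$ is determined by its values on single vectors at one fixed chart.
\end{lemma}
\begin{proof}
By (B3), the right side converges and is horizontal in $\mathbf{z}$. So we may assume $|z_{1}|>\cdots>|z_{l}|>0$. Insert $\one_{\eta}$ on the left, apply (S3) to $u_{l},\dots,u_{1}$ in turn, and rearrange by (B3). The last assertion follows by horizontality.
\end{proof}

\begin{thm}\label{genus0}
If $\iota$ is injective, then $(F,m,\iota)$ is a logarithmic conformal full field algebra over $V\otimes V$.
\end{thm}
\begin{proof}
Properties 1, 2 and 4 of Definition \ref{ffa} follow from Proposition \ref{sphere} and (S3). Property 3 holds in the chambers, and hence everywhere. In property 5, the discs with centers $z_{i}$ and radii slightly larger than $\max_{p}|z_{p}^{(i)}|$ are disjoint. So the multiple series converges absolutely by (B3). Lemma \ref{ope}, applied to one disc at a time, identifies its sum.
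\end{proof}

\section{Lagrangian algebras, invariant bilinear forms and sewing}

Following Davydov and Runkel \cite{DR}, we call an algebra $F$ {\it Lagrangian} if every local $F$-module is a direct sum of copies of $F$. In this section and the next, $F$ is Lagrangian.

Let $\mathfrak{A}\subset\End_{\C}F$ be the algebra generated by the coefficients of all the series $\BY(u;z)$. An $\mathfrak{A}$-stable subspace of $F$ is a local $F$-module, so it is $0$ or $F$ by comparison of lengths. An $\mathfrak{A}$-endomorphism preserves the finite-dimensional weight spaces, so it has an eigenvalue and is a scalar.

\begin{lemma}\label{separate}
Let $\phi^{1},\dots,\phi^{r}\in\Cor(\Sigma)$ be linearly independent, and let $t_{1},\dots,t_{r}\in F^{\otimes k}$ be placed at the charts of $Q$. Let $\Omega\subset\Sigma\setminus Q$ be an open set meeting every component. If $\sum_{i}\phi^{i}(a,t_{i})=0$ for all $a$ supported in $\Omega$, then all $t_{i}$ vanish.
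\end{lemma}
\begin{proof}
By horizontality, the relation holds for all $a$ supported in $\Sigma\setminus Q$. By (S3), the space $N\subset\C^{r}\otimes F^{\otimes k}$ of all such tuples $(t_{i})$ is stable under $\mathfrak{A}^{\otimes k}$. By the density theorem, $N=N_{0}\otimes F^{\otimes k}$ for some $N_{0}\subset\C^{r}$. Taking $\one^{\otimes k}$ shows that the elements of $N_{0}$ are linear relations among the $\phi^{i}$. Thus $N_{0}=0$.
\end{proof}

The next result says that any module around which the fields of $F$ are single-valued can be replaced by fields of $F$.

\begin{prop}\label{key}
The map
\[
\Cor(\Sigma)\otimes\Hom(X,F^{\otimes k})\longrightarrow\Cor(\Sigma,Q;X)
\]
sending $\phi\otimes f$ to the system $\phi(a,f(x))$ is bijective.
\end{prop}
\begin{proof}
It is injective by Lemma \ref{separate}. Both sides are left exact contravariant functors of $X$, so it suffices to prove surjectivity for product modules. We may then remove the points of $Q$ one at a time. Let $q\in Q$ have chart $\xi$ and carry $Y\in\mathcal{D}$. We include the vectors at the other points of $Q$ in the symbol $a$.

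Let $\phi$ be a system and let $M=F\boxtimes Y$ be the induced $F$-module. By (F1), there are unique full blocks $\psi$, with $M$ at $q$, such that
\begin{equation}\label{key1}
\phi(a,v_{\xi-z},y)=\psi(a,\Y_{F,Y}(v;z)y)
\end{equation}
for one small $z>0$. Both sides are horizontal in $z$. So (\ref{key1}) holds for all small $z\neq 0$, and $\psi$ does not depend on $z$. By Lemma \ref{basic}, $\psi$ is a system on $\Sigma\setminus Q$. We claim that, for small $z_{1}\ne 0$ and every choice of $\log z_{1}$,
\begin{equation}\label{key2}
\psi(a,u_{\xi-z_{1}},w)=\psi(a,\Y_{M}(u;z_{1})w),\qquad w\in M.
\end{equation}
By horizontality we may take $z_{1}>0$. Choose $z_{2}$ with $z_{1}>z_{2}>z_{1}-z_{2}$. Both sides of (\ref{key2}) are full blocks, so by (F1) it suffices to substitute $w=\Y_{F,Y}(v;z_{2})y$. By the definition of the induced action, (B3) and (\ref{key1}), the right side becomes
\[
\psi\big(a,\Y_{F,Y}(\BY(u;z_{1}-z_{2})v;z_{2})y\big)=\phi\big(a,(\BY(u;z_{1}-z_{2})v)_{\xi-z_{2}},y\big).
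\]
The left side becomes $\phi(a,u_{\xi-z_{1}},v_{\xi-z_{2}},y)$. These agree by (S3), proving (\ref{key2}).

Let $N$ be the space of $w\in M$ with $\psi(a,w)=0$ for all $a$. By (\ref{key2}), $N$ is stable under the coefficients of $\Y_{M}$, so it is an $F$-submodule. The left side of (\ref{key2}) is single-valued in $z_{1}$, so $M/N$ is local. Hence $M/N\cong F^{\oplus r}$ for some $r$. Let $\pi_{i}:M\to F$ be the resulting projections. Then $\psi(a,w)=\sum_{i}\psi^{i}(a,\pi_{i}w)$, where each $\psi^{i}$ is a system with $F$ at $q$ that satisfies (\ref{key2}) with $\BY$ in place of $\Y_{M}$.

For $a$ not involving $q$, define $\phi^{i}(a)=\psi^{i}(a,\one)$ and $\phi^{i}(a,v_{\xi})=\psi^{i}(a,v)$. These are full blocks, by (B2). For small $z$, including $z=0$, (\ref{key2}) gives $\phi^{i}(a,v_{\xi-z})=\psi^{i}(a,e^{D_{z}}v)$. So $\phi^{i}$ remains horizontal as a point passes through $q$. Condition (S3) at $q$ is (\ref{key2}), and the other instances of (S2) and (S3) are immediate. Thus $\phi^{i}$ is a system on $\Sigma\setminus(Q\setminus\{q\})$. Finally, $j=\Y_{F,Y}(\one;z)$ is a module map $Y\to M$ independent of $z$, and (\ref{key1}) gives $\phi(a,y)=\sum_{i}\phi^{i}(a,(\pi_{i}jy)_{\xi})$.
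\end{proof}

\begin{thm}\label{form}
The space $\Cor(\PP)$ is spanned by a nonzero M\"obius invariant system $Z_{0}$. The bilinear form $(v,w)=Z_{0}(v_{\zeta},w_{1/\zeta})$ is nondegenerate, symmetric and invariant:
\begin{equation}\label{invariant}
(\BY(u;z)v,w)=\big(v,\BY(e^{zL^{L}(1)+\bar zL^{R}(1)}(-z^{-2})^{\LL}u;z^{-1})w\big).
\end{equation}
\end{thm}
\begin{proof}
Propositions \ref{sphere} and \ref{key} give $\Cor(\PP)\ne0$. Two-point functions define a weight-preserving map $\Cor(\PP)\otimes F\to F'$, sending $\phi\otimes w$ to $v\mapsto\phi(v_{\zeta},w_{1/\zeta})$. If $\sum_{i}\phi^{i}\otimes w_{i}$ is in its kernel, Lemma \ref{ope} gives $\sum_{i}\phi^{i}(a,(w_{i})_{1/\zeta})=0$ for all $a$. So the map is injective by Lemma \ref{separate}. Comparing dimensions of weight spaces shows that $\dim\Cor(\PP)=1$ and that the form is nondegenerate.

The perfect group $PSL_{2}(\C)$ acts trivially on this line. Invariance under $1/\zeta$ gives symmetry. Expanding $Z_{0}(u_{\zeta-z},v_{\zeta},w_{1/\zeta})$ by (S3) at $0$ and at $\infty$ gives (\ref{invariant}), because $\U(g)=e^{zL(1)}(-z^{-2})^{L(0)}$ for $g(t)=(z+t)^{-1}-z^{-1}$.
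\end{proof}

We fix $Z_{0}$ and identify $F'$ with $F$. Let $\xi,\varpi$ be charts on a compact Riemann surface $\tilde\Sigma$, mapping disjoint sets onto discs of radius $R>1$. Let $\Sigma$ be obtained by sewing them. Then $\xi=1/\varpi$ is a coordinate on an annulus $R^{-1}<|\xi|<R$ in $\Sigma$. For $\phi\in\Cor(\tilde\Sigma)$ and an operator $t\in F\otimes F'$, write
\[
\phi(a;t)=\sum_{\alpha}\phi\big(a,(te_{\alpha})_{\xi},(e^{\alpha})_{\varpi}\big),
\]
where $e_{\alpha},e^{\alpha}$ are homogeneous dual bases. Given an insertion $a$ on $\Sigma$, choose a circle $|\xi|=s$ in the annulus avoiding its support. Cutting along this circle, regard $a$ as an insertion on $\tilde\Sigma$ outside the discs $|\xi|\le s$ and $|\varpi|\le1/s$. Put
\begin{equation}\label{sew}
(\mathcal{S}\phi)(a)=\sum_{h}\phi(a;P_{h}).
\end{equation}

\begin{thm}\label{sewing}
The series {\rm (\ref{sew})} converges absolutely, is independent of $s$, and defines an isomorphism $\mathcal{S}:\Cor(\tilde\Sigma)\to\Cor(\Sigma)$. Consequently $\dim\Cor(\Sigma)=1$ for every compact Riemann surface $\Sigma$.
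\end{thm}
\begin{proof}
Convergence is (B3). Suppose that $a$ avoids $s\le|\xi|\le s'$. For $f,g\in\End_{\mathcal{D}}F$ and $s<|z|<s'$, consider
\begin{equation}\label{tube}
\sum_{h,h'}\phi\big(a;P_{h}\,f\,\BY(u;z)\,g\,P_{h'}\big).
\end{equation}
This is the sewing of $\tilde\Sigma$ with a three-pointed sphere along two pairs of charts. So it converges absolutely and is real analytic in $z$. If $f=1$, summing first over $h$ and using (S3) at $\xi$ gives $\sum_{h'}\phi(a,u_{\xi-z};gP_{h'})$. If $g=1$, summing first over $h'$ and using (\ref{invariant}) and (S3) at $\varpi$ gives $\sum_{h}\phi(a,u_{1/\varpi-z};fP_{h})$.

With $f=g=1$, this shows that (\ref{sew}) does not change when the circle crosses one point. By continuity the same holds when it crosses several at once. Conditions (S1)--(S3) are local in the configuration and follow from (B3). So $\mathcal{S}\phi$ is a system.

Let $\Omega$ be the complement of $|\xi|=1$ in $\Sigma$, viewed also as a subset of $\tilde\Sigma$. If $\mathcal{S}\phi=0$, the uniqueness in (F2), applied to the blocks $e\mapsto\phi(a;\hat1(e))$, gives $\phi(a;P_{h})=0$ for all $h$ and all $a$ supported in $\Omega$. So $\phi=0$ by Lemma \ref{separate}.

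Now let $\chi\in\Cor(\Sigma)$. By (F2) and Lemma \ref{basic}, its restriction to $\Omega$ is the sewing of a system on $\tilde\Sigma$ with $E$ at $(\xi,\varpi)$. By Proposition \ref{key}, there are linearly independent $\phi^{i}\in\Cor(\tilde\Sigma)$ and $f_{i}\in\End_{\mathcal{D}}F$ such that
\begin{equation}\label{chi}
\chi(a)=\sum_{i}\sum_{h}\phi^{i}(a;f_{i}P_{h})
\end{equation}
on $\Omega$. Fix $s<1<s'$ and let $a$ avoid $s\le|\xi|\le s'$. For $1<|z|<s'$, the function $\chi(a,u_{\xi-z})$ is the sum over $i$ of (\ref{tube}) with $(\phi,f,g)=(\phi^{i},1,f_{i})$. For $s<|z|<1$, it is the corresponding sum with $(\phi^{i},f_{i},1)$. All three functions are real analytic on $s<|z|<s'$. Hence
\[
\sum_{h,h'}\sum_{i}\phi^{i}\big(a;P_{h}[\BY(u;z),f_{i}]P_{h'}\big)=0.
\]
The left side is the sewing of a full block over $\tilde\Sigma\sqcup\PP$ along two pairs. Compose this block with $\hat1$ at each pair and apply the uniqueness in (F2) twice. It follows that the inner sum vanishes for each $h,h'$. By Lemma \ref{separate}, every $f_{i}$ commutes with $\mathfrak{A}$, and so is a scalar. Thus (\ref{chi}) says that $\chi=\mathcal{S}(\sum_{i}f_{i}\phi^{i})$ on $\Omega$, and by continuity everywhere.

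Finally, sewing can join components, and a connected surface is obtained from $\PP$ by sewing pairs of charts. So the last assertion follows from Theorem \ref{form}.
\end{proof}

\section{The conformal anomaly and modular invariance}

A {\it presentation} $\s$ of a compact Riemann surface $\Sigma$ consists of finitely many copies of $\PP$, pairs of charts on them mapping disjoint sets onto discs of radius greater than $1$, and an isomorphism of the sewn surface with $\Sigma$. Sewing copies of $Z_{0}$ gives a nonzero system $Z_{\s}\in\Cor(\Sigma)$. By (B3), the order of sewing is irrelevant. For two presentations of $\Sigma$, Theorem \ref{sewing} gives
\[
Z_{\s}=\lambda(\s,\s')Z_{\s'},\qquad\lambda(\s,\s')\in\C^{\times}.
\]
To determine $\lambda$ we may assume that $\Sigma$ is connected. We use the standard description of deformations by the stress tensor; compare \cite{TUY}.

\begin{lemma}\label{vary}
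Let $\s_{b},\s'_{b}$ be holomorphic families of presentations of one holomorphic family $\Sigma_{b}$. Then $\lambda=\lambda(\s_{b},\s'_{b})$ is smooth in $b$, and $d\lambda/\lambda=c\vartheta$ for a real one-form $\vartheta$ independent of $V$ and $F$.
\end{lemma}
\begin{proof}
Locally in $b$, choose a holomorphic family of charts $\eta_{b}$ at points $p_{b}$ off the sewing circles. By (B3), $Z_{\s_{b}}(u_{\eta_{b}})$ is real analytic in $b$ and can be differentiated termwise. By Lemma \ref{ope}, it is nonzero for some $u$. So $\lambda$ is smooth. It suffices to compute its derivatives at $b=0$ when the base is a disc.

Since $\Sigma_{0}\setminus p_{0}$ is Stein, $\partial_{b}$ lifts to a holomorphic section $y$, along $\Sigma_{0}\setminus p_{0}$, of the tangent bundle of the total space. On the parts of the spheres of $\s_{0}$ retained in sewing, write $y=\partial_{b}+v$, where $v$ is a holomorphic vector field. Let $\xi$ run over $\eta$ and all the sewing charts. At $b=0$, write
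\[
a_{\xi}=\partial_{b}\xi_{b},\qquad h_{\xi}=y(\xi_{b})=a_{\xi}+v(\xi)
\]
as functions of $\xi$. The function $a_{\xi}$ is holomorphic at $0$.

Let $\Phi$ be a term of the sewing series, that is, a product of values of $Z_{0}$ on fixed vectors at these charts. Let $T_{\xi}(z)$ be the same expression with the additional insertion $\iota(\omega\otimes\one)_{\xi-z}$. It is holomorphic in $z\ne 0$. By (B1) and (S3),
\[
\partial_{b}\Phi=-\sum_{\xi}\frac{1}{2\pi i}\oint a_{\xi}T_{\xi}\,dz.
\]
We use circles of radius slightly greater than $1$ for the sewing charts, and a small circle for $\eta$. The quadratic differential $T_{\xi}\,d\xi^{2}$ differs from its analogue for the coordinate $\zeta$ by $c\Phi/12$ times a Schwarzian derivative. The product of that analogue with $v$ is a holomorphic one-form outside the circles. Cauchy's theorem therefore gives
\[
\partial_{b}\Phi=-\sum_{\xi}\frac{1}{2\pi i}\oint h_{\xi}T_{\xi}\,dz+c\alpha\Phi,
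\]
where $\alpha\in\C$ depends only on $y$ and the charts.

Now sum the sewing series. For a sewn pair, $\xi_{b}\varpi_{b}=1$ implies $h_{\xi}\partial_{\xi}=h_{\varpi}\partial_{\varpi}$. The two summed quadratic differentials agree on the annulus by Theorem \ref{sewing}, since the transition function is M\"obius. The two circles have opposite orientations, so their contributions cancel. We obtain
\[
\partial_{b}Z_{\s_{b}}(u_{\eta_{b}})=-\frac{1}{2\pi i}\oint h_{\eta}(z)Z_{\s_{0}}\big(\iota(\omega\otimes\one)_{\eta-z},u_{\eta}\big)\,dz+c\alpha Z_{\s_{0}}(u_{\eta}).
\]
The same formula holds for $\s'$, with the same $h_{\eta}$ and a constant $\alpha'$. Hence $\partial_{b}\lambda=c(\alpha-\alpha')\lambda$. The computation on $\overline{\Sigma}$, with $\one\otimes\omega$, gives $\partial_{\bar b}\lambda=c\,\overline{(\alpha-\alpha')}\lambda$.
\end{proof}

Let $V_{E_{8}}$ be the $E_{8}$ lattice vertex operator algebra. It is holomorphic of central charge $8$, so $V_{E_{8}}\otimes V_{E_{8}}$ is Lagrangian. Let $\lambda_{0}$ be the function $\lambda$ for this algebra, and put $A=\frac18\log|\lambda_{0}|$. This real function depends only on the two presentations.

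\begin{thm}\label{anomaly}
For any two presentations of $\Sigma$, we have $Z_{\s}=e^{cA(\s,\s')}Z_{\s'}$.
\end{thm}
\begin{proof}
Put $\kappa=\lambda e^{-cA}$. It satisfies $\kappa(\s,\s')\kappa(\s',\s'')=\kappa(\s,\s'')$. By Lemma \ref{vary}, it is locally constant in holomorphic families.

Let $g$ be the genus of $\Sigma$, and let $\mathcal{T}$ be the Teichm\"uller space of genus $g$ with three marked points. Its universal family locally has holomorphic families of presentations. Indeed, the annular coordinates of a presentation of one fiber extend to nearby fibers, and cutting and capping then gives locally trivial families of spheres. On overlaps, $\kappa$ defines a locally constant \v{C}ech cocycle. This is a coboundary because $\mathcal{T}$ is simply connected. Hence there is a $\C^{\times}$-valued function $k(t,\s)$ of $t\in\mathcal{T}$ and a presentation of the fiber at $t$, locally constant in holomorphic families, with
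\[
\kappa(\s,\s')=k(t,\s)/k(t,\s').
\]
It is unique up to a constant factor, so the pure mapping class group acts on it by a character.

Any simple closed curve is isotopic to a sewing circle $|\xi|=1$ of some presentation. Replacing $\xi$ by $e^{2\pi is}\xi$, $0\le s\le1$, returns to the same presentation and changes the marking by the Dehn twist about that curve. Dehn twists generate the group, so the character is trivial. Moving the three marked points does not change $k$ either. Thus $k$ is a function of the presentation alone, constant under deformation.

By deformation, we can shrink the discs of any presentation and then make all its charts M\"obius. If a sewn pair joins two different spheres, sew it to obtain a presentation with fewer spheres. This turns $Z_{0}\otimes Z_{0}$ into $Z_{0}$, as one sees from $\sum_{\alpha}(v,e_{\alpha})(e^{\alpha},w)=(v,w)$. So $\lambda=\lambda_{0}=1$ for this move, and $k$ is unchanged. We arrive at one sphere with $g$ pairs of M\"obius charts. Such presentations form a connected family, since small discs can be moved freely. Hence $k$ is constant and $\kappa=1$.
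\end{proof}

For $q=e^{2\pi i\tau}$, the charts $\zeta/q$ and $1/\zeta$ give a presentation $\s_{\tau}$ of the torus $\C^{\times}/q^{\Z}$. For $1>|z_{1}|>\cdots>|z_{n}|>|q|$, the value of $|q|^{-c/12}Z_{\s_{\tau}}$ on the vectors $(u_{j})_{\zeta-z_{j}}$ is
\begin{equation}\label{trace}
\Tr_{F}\BY(u_{1};z_{1})\cdots\BY(u_{n};z_{n})\,q^{L^{L}(0)-c/24}\,\bar q^{L^{R}(0)-c/24}.
\end{equation}

\begin{cor}\label{modular}
The traces {\rm (\ref{trace})} are modular invariant: every isomorphism between two such tori identifies the corresponding systems $|q|^{-c/12}Z_{\s_{\tau}}$.
\end{cor}
\begin{proof}
For $V_{E_{8}}\otimes V_{E_{8}}$, the value of $Z_{\s_{\tau}}$ on the empty insertion is $|q\,j(\tau)|^{2/3}$. So $A(\s_{\tau},\s_{\tau'})=\frac1{12}\log|q/q'|$ for isomorphic tori with $j(\tau)\ne0$, and by continuity for all isomorphic tori.
\end{proof}

\section{Norms on modules and trace class operators}

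Let $W$ be a $V^{\otimes N}$-module and $L(0)=\sum_{i}L_{i}(0)$. For homogeneous $a\in V$, write $Y(a,z)=\sum_{m}a_{m}z^{-m-\wt a}=\sum_{n}a_{(n)}z^{-n-1}$, and put $L_{m}=\omega_{m}$. A superscript $i$ on a mode indicates the tensor factor through which it acts; we omit it when it plays no role.

A {\it level grading} is a grading $W=\bigoplus_{n\in\N}W(n)$ by finite-dimensional spaces such that $a_{m}W(n)\subset W(n-m)$ and, for some fixed monic polynomial $f$,
\begin{equation}\label{level}
f(L(0)-n)W(n)=0\quad\text{for all }n.
\end{equation}
Since $W$ has finite length, the integer part of the weight minus the lowest weight defines a level grading. Duals and tensor products of level gradings are level gradings.

Choose $d\ge2$ with $V=V_{\le d}+C_{2}(V)$, and a homogeneous basis $B$ of $V_{\le d}$. By \cite[Proposition 8]{GN} and \cite[Lemma 2.4]{Mi}, $V$ is spanned by the vectors obtained from $\one$ by applying $k$ operators $a_{(-n)}$, $a\in B$, with distinct positive integers $n$. Such a vector has weight at least $k(k-1)/2$, and its vertex operator is a normally ordered product of derivatives of fields from $B$.

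Call a product of modes {\it ordered} if it consists of modes of index $\le0$ followed by modes of index $>-d$. We have obtained the following description.
\begin{description}
\item[(N)] For homogeneous $v\in V$, the mode $v_{s}$ is a linear combination, finite on each level, of ordered products of modes of elements of $B$. Each product has $k\le1+\sqrt{2\wt v}$ factors. Its indices $m_{1},\dots,m_{k}$ have sum $s$, and the weights of its elements of $B$ have sum at most $\wt v$. Its coefficient is bounded by $C_{v}(1+\sum|m_{j}|)^{\wt v}$.
\end{description}
An ordered product of $k$ modes from level $n$ to level $n'$ passes only through levels at most $\max(n,n')+kd$.

\begin{defn}
Norms on the spaces $W(n)$ are {\it tame} if there are $K,\nu\geq 1$ such that
\[
\|L^{i}_{m}w\|\le K(1+|m|)^{\nu}(n+1)\|w\|,\qquad
\|a^{i}_{m}w\|\le K(1+|m|)^{\nu}(n+1)^{\nu}\|w\|
\]
for all $i,m,n$, all $a\in B$ and all $w\in W(n)$.
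\end{defn}

Dual norms of tame norms are tame, because $V_{\le d}$ is stable under $L(1)$. On a tensor product, the $\ell^{1}$-sums of the projective tensor norms of tame norms are tame.

\begin{prop}\label{tame}
Every module with a level grading has tame norms.
\end{prop}
\begin{proof}
Choose $n_{0}$ such that the levels $\le n_{0}$ generate $W$ and their sum meets every nonzero submodule nontrivially. This is possible since $W$ has finite length. Fix norms $|\cdot|$ on these levels.

Consider words in the letters $L^{i}_{m}$ and $a^{i}_{m}$, $a\in B$, regarded as distinct symbols. Each word is given a starting level; words passing through a negative level act as zero and are discarded. Let $\nu_{0}\in\N$ and $K$ be large constants, and put $e(L)=1$ and $e(a)=\nu_{0}\wt a+1$. For a letter going from level $n$ to level $n-m$, put $p=1+\max(n,n-m)$. Define its cost to be $Kp(1+|m|)$ for $L_{m}$, and $(Kp)^{e(a)}$ for $a_{m}$. The cost of a word is the product of the costs of its letters.

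We claim that, for suitable $\nu_{0}$ and $K$, a word starting and ending at levels $\le n_{0}$ has operator norm at most its cost. We use induction first on the sum of $e$ over the letters, and then on the number of pairs in which a letter of nonnegative index stands to the left of one of negative index. If there is no such pair, all levels are at most $n_{0}$. The claim then holds once $K$ exceeds the norms of the finitely many letters between these levels.

Otherwise there are adjacent letters $x_{l}y_{-m}$ with $l\ge0$ and $m>0$. Let $p-1$ be the level between them, so that $l,m<p$. Interchanging them multiplies the cost by at most
\[
(1-l/p)(1-m/p)\le1-(l+m)/(2p).
\]
It therefore suffices to express $[x_{l},y_{-m}]$ by words with smaller sum of $e$ and with {\it relative cost} at most $(l+m)/(2p)$. Here relative cost means the sum of the costs, weighted by the absolute values of the coefficients, divided by the cost of $x_{l}y_{-m}$. We may assume that both letters act through the same factor. Below, $C$ depends only on $V$ and $B$.

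For $[L_{l},L_{-m}]$, the Virasoro relation gives relative cost at most $(l+m)/(Kp)+|c|l/(Kp)^{2}$. Next,
\[
[L_{l},a_{-m}]=((\wt a-1)l+m)a_{l-m}+\sum_{j\ge1}\binom{l+1}{j+1}(L(j)a)_{l-m}.
\]
Each $L(j)a$ is a combination of elements of $B$ of smaller weight. So the relative cost is at most $C(l+m)/(Kp)+Cp^{d+1}(Kp)^{-\nu_{0}}$. The same holds for $[a_{l},L_{-m}]$.

Finally, $[a_{l},b_{-m}]=\sum_{j\ge0}\binom{l+\wt a-1}{j}(a_{(j)}b)_{l-m}$, and $\wt a_{(j)}b<\wt a+\wt b$. Expand by (N). The words that occur have at most $C$ letters and levels below $Cp$. The absolute values of their coefficients have sum at most $Cp^{C}$. Each has sum of $e$ at most $e(a)+e(b)-\nu_{0}+C$. The relative cost is thus at most $C'(Kp)^{2C-\nu_{0}}$, where $C'$ depends on $\nu_{0}$ but not on $K$. Choosing first $\nu_{0}$ and then $K$ large proves the claim.

For $w\in W(n)$, let $\|w\|$ be the infimum of $\sum_{j}\mathrm{cost}(x_{j})|w_{j}|$ over all expressions $w=\sum_{j}x_{j}w_{j}$, where $w_{j}$ has level at most $n_{0}$ and $x_{j}$ is a word ending at level $n$. These seminorms satisfy the required bounds by construction. Their kernels form a graded submodule. By the claim it is zero in levels $\le n_{0}$, so it is zero.
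\end{proof}

\begin{thm}\label{decay}
Let the charts of a pointed surface map disjoint sets onto discs of radius $R>1$. Let $\psi$ be a block on a module $W$ with tame norms, and let $R^{-1}<\delta<1$. Then the restriction of $\psi$ to $W(n)$ has norm $O(\delta^{n})$. The bound is locally uniform in holomorphic families.
\end{thm}
\begin{proof}
Let $\psi_{n}$ be $\delta^{-n}$ times this restriction, and put $\psi_n=0$ for $n<0$. Choose $R^{-1}<r_{0}<\delta$ and put $r=r_{0}/\delta<1$.

{\it Step 1: a quantitative Ward identity.} Let $U\subset V$ be a finite-dimensional graded subspace stable under all $L(j)$, $j>0$, with a homogeneous basis. We claim that there are $C,l_{0}$ such that, for every basis element $a$, every $i$, every $m\ge l_{0}$ and every $n$,
\begin{equation}\label{ward}
\psi_{n}\circ a^{i}_{-m}=\sum_{j,b}\sum_{l\ge-l_{0}}\gamma_{j,b,l}\;\psi_{n-m-l}\circ b^{j}_{l},\qquad|\gamma_{j,b,l}|\le Cr^{m+l}.
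\end{equation}
Here $b$ runs over the basis, and the coefficients depend on $a,i,m$ but not on $n$.

The space $U$ defines a subbundle of $\mathcal{V}$ of finite rank. Tensor it with $K_{\Sigma}$ and allow poles at the marked points, of a fixed order large enough that $H^{1}$ vanishes. Cover $\Sigma$ by the discs $|\eta_{j}|<R$ and the complement of the discs $|\eta_{j}|\le1/r_{0}$. The \v{C}ech difference map is then a continuous surjection of Fr\'echet spaces.

Let $\sigma_{m}=a\,\eta_{i}^{\wt a-1-m}d\eta_{i}$ on the $i$-th annulus of overlap, and let $\sigma_{m}=0$ on the others. The sequence $r_{0}^{-m}\sigma_{m}$ tends to zero. By the open mapping theorem it lifts to a sequence tending to zero. So there is a global meromorphic section equal to $\sigma_{m}-\tau_{j,m}$ on the $j$-th disc, where $\tau_{j,m}$ has a pole of bounded order and is $O(r_{0}^{m})$ on $|\eta_{j}|=1/r_{0}$. Cauchy's estimates and the definition of a block give (\ref{ward}).

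{\it Step 2: estimates at record levels.} Suppose that $\|\psi_{n}\|$ is unbounded. Then there are infinitely many $H\ge1$ such that $\psi_{H}\ne0$ and $\|\psi_{n}\|\le\|\psi_{H}\|$ for all $n\le H$. From now on $H$ runs over these levels.

Fix $k\geq 1$ and $s\in\Z$. Let $x$ be an ordered product of $k$ modes of elements of $B$, acting through one factor, with indices $m_{j}$ of sum $s$. Put $M=\max(0,-m_{1},\dots,-m_{k})$, so that $|m_{j}|\le kM+|s|$. We claim that
\begin{equation}\label{word}
\|\psi_{H}\circ x\|\le C\,r^{M}(1+M)^{C}H^{\mu k}\|\psi_{H}\|,
\end{equation}
where $C$ depends on $k$ and $s$, but $\mu$ does not. We also claim that (\ref{word}) holds with $\mu=1$ for ordered products of Virasoro modes.

For bounded $M$ this follows from tameness. For large $M$, a mode of index $-M$ has only modes of nonpositive index to its left. Commute it to the far left. Each resulting term is a mode $v_{-m}$, with $v$ in a fixed basis of $V_{\le kd}$ and $m\ge M$, followed by at most $k-1$ of the original modes. The coefficients are polynomially bounded in $M$. By (N) and tameness, a mode $b_{l}$ with $b\in V_{\le kd}$ has norm $O((n+|l|+1)^{\mu_{1}k})$ on $W(n)$, where $\mu_{1}$ is independent of $k$. Apply (\ref{ward}) to $v_{-m}$ with $U=V_{\le kd}$, and use $\|\psi_{H-m-l}\|\le\|\psi_{H}\|$. This gives (\ref{word}) with $\mu=\mu_{1}+\nu$. For Virasoro modes, use $U=\C\one+\C\omega$; then each mode contributes only one factor $H$.

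{\it Step 3: the commutative limit.} For $s\in\Z$, let $\mathcal{B}_{s}$ be the Banach space of bounded sequences $(\varphi_{H})$, $\varphi_{H}\in W(H+s)^{*}$, modulo sequences tending to zero. Let $\mathcal{B}$ be the $\ell^{1}$-sum of the $\mathcal{B}_{s}$. Define
\[
\ell^{i}_{m}:\mathcal{B}_{s}\to\mathcal{B}_{s+m},\qquad(\varphi_{H})\mapsto(H^{-1}\varphi_{H}\circ L^{i}_{m}).
\]
By tameness, $\|\ell^{i}_{m}\|\le K(1+|m|)^{\nu}$. The operators $\ell^{i}_{m}$ commute, since a commutator of two Virasoro modes has norm $O(H)$ and is divided by $H^{2}$.

For $j\ge0$, let $e_{j}\in\mathcal{B}_{-j}$ be the class of $(\psi_{H-j}/\|\psi_{H}\|)$. Then $\|e_{j}\|\le1$ and $\|e_{0}\|=1$. For large $m$, (\ref{ward}) with $U=\C\one+\C\omega$ expresses $\ell^{i}_{-m}e_{j}$ as a combination of the vectors $\ell^{i'}_{l}e_{j+m+l}$, with coefficients $O(r^{m+l})$. So for every monomial $\Pi$ in our commuting operators,
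\[
\sup_{j}\|\Pi\,\ell^{i}_{-m}e_{j}\|\le Cr^{m}\sup_{j}\|\Pi e_{j}\|.
\]
Put $\kappa_{m}=C(1+m)^{\nu}$ for $m\ge0$ and $\kappa_{m}=Cr^{|m|}$ for $m<0$, with $C$ large. By induction,
\[
\|\ell^{i_{1}}_{m_{1}}\cdots\ell^{i_{k}}_{m_{k}}e_{0}\|\le\kappa_{m_{1}}\cdots\kappa_{m_{k}}.
\]
Let $\mathcal{A}$ be the completion of the polynomial ring in the symbols $\ell^{i}_{m}$ for the $\ell^{1}$-norm with these weights on monomials. It is a commutative unital Banach algebra. The map $\Pi\mapsto\Pi e_{0}$ extends continuously to $\mathcal{A}$. Its kernel $\mathcal{I}$ is closed and stable under multiplication by polynomials, so it is an ideal. It is proper since $e_{0}\ne0$. Hence $\mathcal{A}$ has a character $\chi$ vanishing on $\mathcal{I}$, and $|\chi(\ell^{i}_{m})|\le\kappa_{m}$. The series
\[
t_{i}(z)=\sum_{m\in\Z}\chi(\ell^{i}_{m})z^{m}
\]
are therefore holomorphic on $r<|z|<1$. Dividing (\ref{level}) by $H^{\deg f}$ shows that $(\sum_{i}\ell^{i}_{0}-1)^{\deg f}\in\mathcal{I}$. Thus some $t_{i}$ is nonzero.

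{\it Step 4: nilpotence.} Choose an integer $J>\mu(1+2\sqrt{J})$ and put $u=L(-2)^{J}\one$. By (N) and (\ref{word}), $\|\psi_{H}\circ u^{i}_{s}\|=o(H^{J})\|\psi_{H}\|$ for each $s$. On the other hand, $u^{i}_{s}$ is the sum over $m_{1}+\cdots+m_{J}=s$ of an ordered rearrangement of $L^{i}_{m_{1}}\cdots L^{i}_{m_{J}}$. After composing with $\psi_{H}$ and dividing by $H^{J}\|\psi_{H}\|$, this sum converges uniformly in $H$, by the Virasoro case of (\ref{word}). Hence
\[
\sum_{m_{1}+\cdots+m_{J}=s}\ell^{i}_{m_{1}}\cdots\ell^{i}_{m_{J}}\in\mathcal{I}
\]
for all $i$ and $s$, the series being convergent in $\mathcal{A}$. So $t_{i}(z)^{J}=0$ for all $i$, a contradiction.

For a holomorphic family over a small polydisc, Step 1 applies on the total space, where $H^{1}$ vanishes by Grauert's theorem and Cartan's Theorem B. Its constants are then uniform on compact sets of parameters. If the norms were unbounded on such a set, we could choose a parameter for each of infinitely many $H$ so that the inequalities at the start of Step 2 hold. The coefficients in (\ref{ward}) become bounded sequences in $H$, acting on $\mathcal{B}$ by multiplication, and Steps 2--4 are unchanged.
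\end{proof}

A {\it cobordism} is a compact Riemann surface with analytically parametrized boundary circles, each labeled incoming or outgoing. Equivalently, it is the complement of the open unit discs of finitely many labeled charts, which map disjoint subsets of a closed surface onto discs of radius greater than $1$. A presentation of a cobordism is a presentation of this closed surface whose circles avoid the closed unit discs. Gluing an outgoing circle to an incoming one turns a presented cobordism into another.

\begin{thm}\label{segal}
A Lagrangian algebra $F$ has a Hilbert space completion $\mathcal{H}$ with the following properties. For each presented cobordism with $m$ incoming and $n$ outgoing circles, $Z_{\s}$ defines a trace class operator $\mathcal{H}^{\otimes m}\to\mathcal{H}^{\otimes n}$. These operators are continuous in trace norm in holomorphic families. Disjoint union corresponds to tensor product, and gluing corresponds to composition and partial trace. A change of presentation multiplies the operator by the positive number $e^{cA}$.
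\end{thm}
\begin{proof}
Give $F$ a level grading and tame norms, and give $F'$ the dual norms. Convergence of (\ref{trace}) without insertions, for all $0<q<1$, implies $\dim F(n)\leq e^{o(n)}$. By John's theorem, $F(n)$ has a Hilbert norm within a factor $\sqrt{\dim F(n)}$ of its tame norm. Let $\mathcal{H}$ be the Hilbert direct sum of these spaces.

We may assume that every component of the cobordism has boundary, since closed components contribute scalars. At the boundary charts, $Z_{\s}$ is a full block on $F^{\otimes m}\otimes(F')^{\otimes n}$. By Theorem \ref{decay}, its matrix entries in orthonormal bases of the $F(k)$ decay exponentially in the total level. The number of entries of a given total level grows subexponentially. So the entries are absolutely summable, locally uniformly in holomorphic families. This proves the trace class property and continuity. The assertion on disjoint unions holds by definition, the one on gluing is (\ref{sew}), and the last is Theorem \ref{anomaly}.
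\end{proof}

\section{A construction of full conformal field theories in all genera}

The {\it diagonal module} $F_{V}\in\mathcal{D}$ is defined by natural isomorphisms
\begin{equation}\label{diag}
\Hom_{V\otimes V}(X\otimes Y,F_{V})\cong\Hom_{V}(X,Y'),\qquad X,Y\in\mathcal{C}.
\end{equation}
It exists because $\mathcal{C}$ is finite and the right side is left exact in each variable. It is the coend $\int^{W}W\otimes W'$, also known as Li's regular representation \cite{L,GZ4}. For rational $V$ it is the module $\bigoplus_{a}W^{a}\otimes(W^{a})'$ of \cite{HK1}.

Suppose that $V$ is simple and $V\cong V'$. By \cite[Theorem 1.3]{Mc3}, $\mathcal{C}$ is modular. That is, it is a finite ribbon category, in particular rigid, and every object with trivial double braiding with all objects is a sum of copies of $V$. (In the setting of \cite{HK1}, this is Huang's theorem \cite{H2}.) The next proposition is a known property of modular categories; see \cite{SY}. We include a proof for the definition of Lagrangian used here.

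\begin{prop}\label{lagrangian}
If $V$ is simple and self-contragredient, then $F_{V}$ is a Lagrangian algebra.
\end{prop}
\begin{proof}
Write $\beta$ for braidings. Let $G:\mathcal{D}\to\mathcal{C}$ be the exact tensor functor with $G(X\otimes Y)=X\boxtimes Y$. It lifts to a braided functor into the Drinfeld center, with half-braidings
\[
\sigma_{X\otimes Y,M}=(\beta_{X,M}\boxtimes1)(1\boxtimes\beta_{M,Y}^{-1}).
\]
Let $I$ be its right adjoint, with counit $\epsilon$. Since $\Hom(X\boxtimes Y,V)\cong\Hom(X,Y')$, we have $I(V)=F_{V}$. Write $F$ for this object.

The maps $F\boxtimes I(M)\to I(M)$ adjoint to $\epsilon_{V}\boxtimes\epsilon_{M}$ make $F$ an associative unital algebra and $I(M)$ an $F$-module. Naturality of $\sigma$ shows that $F$ is commutative. The twist $\theta_{X}\otimes\theta_{Y}^{-1}$ acts trivially on (\ref{diag}), because $\theta_{Y'}$ is the transpose of $\theta_{Y}$. Since $F$ is a quotient of a sum of product modules, $\theta_{F}=1$.

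By rigidity, $G$ preserves projectives, so $I$ is exact. Every $M\in\mathcal{C}$ is isomorphic to $G(M\otimes V)$; in particular $\epsilon_{M}$ is a split epimorphism. The functor $I$ is the internal Hom out of $V$ for the action of $\mathcal{D}$ on $\mathcal{C}$. So by \cite[Theorem 7.10.1]{EGNO}, it is an equivalence from $\mathcal{C}$ to the category of $F$-modules.

The action on $I(M)$, composed with the double braiding, is adjoint to $(1\boxtimes\epsilon_{V})\sigma_{F,M}(1\boxtimes\epsilon_{M})$. If $I(M)$ is local, it follows that $(1\boxtimes\epsilon_{V})\sigma_{F,M}=\epsilon_{V}\boxtimes1$. The evaluation $\mathrm{ev}:Y'\boxtimes Y\to V$ is $\epsilon_{V}G(f)$ for some $f:Y'\otimes Y\to F$. Hence
\[
(1\boxtimes\mathrm{ev})(\beta_{Y',M}\boxtimes1)(1\boxtimes\beta_{M,Y}^{-1})=\mathrm{ev}\boxtimes1=(1\boxtimes\mathrm{ev})(\beta_{Y',M}\boxtimes1)(1\boxtimes\beta_{Y,M}).
\]
By rigidity, $\beta_{M,Y}^{-1}=\beta_{Y,M}$ for all $Y$. So $M$ is a sum of copies of $V$, and $I(M)$ is a sum of copies of $F$.
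\end{proof}

\begin{thm}\label{main}
Let $V$ be a simple $\N$-graded self-contragredient $C_{2}$-cofinite vertex operator algebra of central charge $c$.
\begin{enumerate}
\item $F_{V}$ is a logarithmic conformal full field algebra over $V\otimes V$ with a nondegenerate symmetric invariant bilinear form.
\item On every compact Riemann surface, its systems of correlation functions form a one-dimensional space. Sewing converges absolutely and gives isomorphisms between these spaces.
\item The correlation functions computed from two presentations of a surface differ by the factor $e^{cA}$, where $A$ is real and independent of $V$. The genus-one traces {\rm (\ref{trace})} are modular invariant.
\item $F_{V}$ has a Hilbert space completion on which cobordisms of all genera act projectively by trace class operators, compatibly with gluing, as in Theorem \ref{segal}.
\end{enumerate}
The same conclusions hold for every Lagrangian algebra in $\mathcal{D}$.
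\end{thm}
\begin{proof}
The unit of an algebra is injective because $V\otimes V$ is simple. Now combine Proposition \ref{lagrangian} with Theorems \ref{genus0}, \ref{form}, \ref{sewing}, \ref{anomaly} and \ref{segal} and Corollary \ref{modular}.
\end{proof}

\begin{cor}
For such a $V$, let $W^{a}$ be the irreducible modules, $\chi_{a}$ their characters and $P^{a}$ their projective covers. The torus partition function of $F_{V}$ is
\[
\sum_{a,b}[P^{a}:W^{b}]\,\chi_{a}(\tau)\overline{\chi_{b}(\tau)},
\]
and it is invariant under $SL_{2}(\Z)$.
\end{cor}
\begin{proof}
Let $P^{b'}$ be the projective cover of $(W^{b})'$. By (\ref{diag}), the multiplicity of $W^{a}\otimes(W^{b})'$ in $F_{V}$ is $\dim\Hom(P^{a},(P^{b'})')$. This equals $[P^{a}:W^{b}]$, since $(P^{b'})'$ is the injective hull of $W^{b}$. Apply Corollary \ref{modular} without insertions.
\end{proof}

Finally, we show that simplicity and self-duality cannot be dropped.

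\begin{prop}\label{converse}
Let $V$ be $\N$-graded and $C_{2}$-cofinite. If $F_{V}$ admits the structure of a logarithmic conformal full field algebra over $V\otimes V$, then $V\cong V'$. If moreover $V_{(0)}=\C\one$, then $V$ is simple.
\end{prop}
\begin{proof}
Under (\ref{diag}), the injective map $\iota$ corresponds to a module map $g:V\to V'$. By naturality, $\iota$ vanishes on $(\ker g)\otimes V$. So $g$ is injective, and it is bijective by comparison of weight spaces. If $V_{(0)}=\C\one$, a proper ideal has no nonzero element of weight zero. Its annihilator in $V'\cong V$ is then a submodule containing $\one$. So the annihilator is all of $V'$, and the ideal is zero.
\end{proof}

\end{document}
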